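\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\def\dd{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Coulomb point particles in dimension three]{Mean-field approximation of three-dimensional Coulomb point particles on a logarithmic time scale}
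\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ point particles in $\R^3$ with independent initial data, interacting through the exact Coulomb or Newton force in the mean-field scaling. There is no cutoff and no noise, and the data need not be monokinetic or close to equilibrium.

We first bound the joint density of the parameters of close encounters under the true dynamics. We then show that the particles follow the characteristics of the Vlasov--Poisson system, with error $N^{-1/2}$ up to logarithms, until a time which is a negative power of $\ln N$. The normalized error of a tagged particle converges to a Brownian motion with the Landau--Chandrasekhar diffusion matrix. Times independent of $N$ are not reached.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the derivation of the three-dimensional Vlasov--Poisson system from the motion of point charges or point masses. Let
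\[
K(x):=\pm\frac{x}{|x|^3},\qquad x\in\R^3,
\]
with the sign $+$ for a plasma and $-$ for a stellar system. The positions and velocities $z_i=(x_i,v_i)$ of the particles obey
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=F_i(x):=\frac1N\sum_{j\neq i}K(x_i-x_j),\qquad 1\leq i\leq N.
\end{equation}
When the initial data are independent with density $f_0$, one expects the empirical measure to stay close to the solution of
\begin{equation}\label{vp}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
&E=K\ast\rho,\qquad \rho=\int_{\R^3} f\dd v,\qquad f(0)=f_0.
\end{aligned}\right.
\end{equation}
Proving this on a fixed time interval is a well-known open problem \cite{Jabin,NN}, and we do not settle it. We prove it, with a nearly optimal rate, on an interval whose length is a negative power of $\ln N$, and we identify the first correction.

Lipschitz forces were treated by Braun and Hepp \cite{BH} and by Dobrushin \cite{Dobrushin}. Hauray and Jabin \cite{HJ} allowed singularities $|x|^{-s}$ with $s<1$, and Jabin and Wang \cite{JW} allowed all bounded forces.

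For the repulsive Coulomb force, Duerinckx and Serfaty \cite[Appendix]{Serfaty} obtained the limit for monokinetic data with a modulated energy. M\'enard \cite{Menard} carried this method over to the spray model of Moussa and Sueur \cite{MS}. The restriction to a single velocity at each point, common to both works, is what motivated the present one.

Bresch, Duerinckx and Jabin \cite{BDJ} reached locally square integrable forces by a duality argument. Duerinckx and Jabin \cite{DJ} then derived the two-dimensional Vlasov--Poisson system. They explain why their approach cannot reach the three-dimensional Coulomb force, and they report a derivation of the linearized equation near Gibbs equilibrium which does cover this force.

In dimension three, the other results we know of modify the dynamics. Lazarovici and Pickl \cite{LP} cut the force off at distance $N^{-1/3+\epsilon}$. This radius was lowered by Grass \cite{Grass}, and then to $N^{-5/12+\epsilon}$ by Feistl-Held and Pickl \cite{FP}. With noise on the velocities, Feng and Wang \cite{FW} treated the repulsive Coulomb force. Nam and Nguyen \cite{NN} treated all sub-Coulomb forces with a vanishing noise.

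The difficulty can be seen from orders of magnitude. An encounter at distance $d$ changes a velocity by $(Nd)^{-1}$, and the derivative of this change with respect to $d$ is $(Nd^2)^{-1}$. The closest encounter of a typical particle has $d\approx N^{-1/2}$. This is the scale responsible for the exponential instability of the $N$-body problem \cite{GHH}. It is also the distance between a particle and its mean-field trajectory. Hence the mean-field trajectories do not predict the close encounters, whose statistics must be obtained for the true dynamics, down to $d\approx N^{-1}$.

\subsection{Main results}

Let $f_0\in\mathcal C^2_c(\R^6)$ be a probability density. By \cite{Pfaffelmoser}, System \eqref{vp} has a global classical solution. For $0\leq t\leq1$ its support and the density $\rho$ are bounded, and $E$ is bounded and Lipschitz in $x$. We take $z_1(0),\dots,z_N(0)$ independent with density $f_0$, and we denote by $\bar z_i=(\bar x_i,\bar v_i)$ the characteristics
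\[
\dot{\bar x}_i=\bar v_i,\qquad \dot{\bar v}_i=E(t,\bar x_i),\qquad \bar z_i(0)=z_i(0).
\]
They are independent and $\bar z_i(t)$ has density $f(t)$. We set
\[
\ell:=\lceil\ln N\rceil,\qquad T:=\ell^{-70}.
\]

\begin{theorem}\label{main}
For either sign of $K$ there is a constant $C$, depending only on $f_0$, such that the following holds for large $N$ with probability at least $1-C\ell^{-7}$. The solution of \eqref{newton} exists on $[0,T]$, no two particles come closer than $1/N$, and
\begin{equation}\label{rate}
\frac1N\sum_{i=1}^N\sup_{0\leq t\leq T}|z_i(t)-\bar z_i(t)|^2\leq C\frac{\ell^{10}}{N}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For every $1$-Lipschitz function $\phi$, with probability at least $1-C\ell^{-7}$,
\[
\sup_{0\leq t\leq T}\bigg|\frac1N\sum_{i=1}^N\phi(z_i(t))-\int\phi f(t)\bigg|\leq C\frac{\ell^5}{\sqrt N}.
\]
\end{corollary}

\begin{remark}
Since $T\to0$, the content of these statements lies in the rate. The error is smaller than every power of $T$. For smooth data, the particles therefore reproduce every term of the expansion in time of the nonlinear system \eqref{vp}, including all those in which the field reacts to the change of $f$. The exponent $70$ is not optimized. The proof does need some power of $\ln N$, because it sums $|\nabla K|$ over all scales and bounds the size of the largest cluster.
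\end{remark}

The next theorem describes the error, and shows that the power of $N$ in \eqref{rate} cannot be improved. Let
\[
\mathbb D(x,v):=2\pi\int_{\R^3}\bigg(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\bigg)\frac{f_0(x,v-w)}{|w|}\dd w.
\]

\begin{theorem}\label{clt}
For $0\leq t\leq1$ set
\[
\Xi_N(t):=\sqrt{\frac N{T\ln N}}\,\big(v_1(Tt)-\bar v_1(Tt)\big),
\]
and $\Xi_N:=0$ if the solution of \eqref{newton} does not exist on $[0,T]$. Then the finite-dimensional distributions of $(z_1(0),\Xi_N)$ converge to those of $(z,\mathbb D(z)^{1/2}\mathcal B)$, where $z$ has density $f_0$ and $\mathcal B$ is an independent standard Brownian motion in $\R^3$.
\end{theorem}

\begin{remark}
The matrix $\mathbb D$ and the Coulomb logarithm were computed by Landau \cite{Landau} and Chandrasekhar \cite{Chandra} under the assumption of independent encounters. The new point is that they are obtained from the deterministic dynamics \eqref{newton}.
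\end{remark}

Both theorems rest on a density estimate, Theorem \ref{density}. To prove it we deform \eqref{newton} into a system in which a few tagged particles have prescribed accelerations. During the deformation we move the initial data of \emph{all} the particles, so that every close encounter in the system is almost preserved. Perturbations are then never amplified by the factors $(Nd^2)^{-1}$, and the resulting change of variables almost preserves the measure.

Several ideas are borrowed. The parametrization of a cluster by a tree of collisions comes from Lanford \cite{Lanford}, and dynamical clusters go back to Sinai \cite{Sinai}. Correcting the initial data in order to follow a perturbed orbit is the principle of shadowing, studied numerically for gravitating particles in \cite{QT}. Building a change of variables along a homotopy is Moser's method \cite{Moser}. Particles are sorted according to their close encounters in \cite{Grass,FP}.

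Section \ref{sec2} contains the density estimate. In Section \ref{sec3} we use it to count clusters and to prove the results above.

\section{A density estimate for close encounters}\label{sec2}

From now on $N$ is large, and $C,c$ are positive constants depending only on $f_0$. Let $\cS$ be the support of $f_0$, and let $R$ be such that $|v|\leq R-1$ on the support of $f(t)$ for $0\leq t\leq1$. We put
\[
\sigma:=\ell^5N^{-1/2},\qquad \beta:=\ell^{-22},\qquad |y|_*:=\max(|y|,N^{-2}).
\]
For $0\leq t\leq T$ let $I_t:=[-T,t]$. A \emph{path} is a Lipschitz map $r:I_t\to\R^3$ which is affine on $[-T,0]$, and $\dot r(0)$ is its slope there. All trajectories, including the $\bar x_i$, are extended to $[-T,0]$ by free motion. For a path $r$ we define
\[
a[r]:=\frac1N\int_{I_t}\frac{\dd s}{|r(s)|_*^3},\qquad
q[r]:=\int_{I_t}\Big(\frac1T+\frac1{|r(s)|_*}\Big)\dd s,\qquad W[r]:=a[r]\,q[r].
\]
Then $a[r]\leq W[r]$, and the Cauchy--Schwarz inequality gives
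\begin{equation}\label{kick}
\frac1N\int_{I_t}\frac{\dd s}{|r(s)|_*^2}\leq\sqrt{\frac{W[r]}N}.
\end{equation}
If $x=(x_i)$ is a family of paths and $e=\{i,j\}$ with $i<j$, we write $x_e:=x_i-x_j$. We denote by $a_e=a_{ij}$, $q_e$, $W_e$ the three quantities attached to $x_e$, and by $\dd a_e$ the measure $N^{-1}|x_e(s)|_*^{-3}\dd s$ on $I_t$. For a family $\xi$ of paths we use the seminorm
\[
[\xi]:=\sum_i[\xi_i],\qquad [\xi_i]:=\|\dot\xi_i-\dot\xi_i(0)\|_{L^\infty(I_t)},
\]
and $[\xi]_A$ is the same sum restricted to $i\in A$.

\begin{definition}
A marked tree on a set $A$ of at most $2\ell$ indices is a tree with vertex set $A$, together with a root $o$ and two distinct times $t_\kappa,t_\kappa'\in I_t$ for each edge $\kappa$. For a pair $e\subset A$, let $\pi(e)$ be the set of edges on the way between its two elements, and
\[
\tau_e(s):=\max_{\kappa\in\pi(e)}|s-t_\kappa|.
\]
The defect of a family $(x_i)_{i\in A}$ is $\sum_{e\subset A}\int\tau_e\dd a_e$. Its coordinates are
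\[
\Psi x:=\big(z,(y_\kappa,w_\kappa)_\kappa\big)\in\R^{6|A|},
\]
where
\[
z:=(x_o(0),\dot x_o(0)),\qquad y_\kappa:=x_\kappa(t_\kappa),\qquad w_\kappa:=\frac{x_\kappa(t_\kappa')-x_\kappa(t_\kappa)}{t_\kappa'-t_\kappa}.
\]
\end{definition}

The map $\Psi$ is linear. On affine families, identified with their data at time $0$, it has determinant $\pm1$. The defect depends neither on the root nor on the times $t'_\kappa$.

\begin{definition}
Given a marked tree on $A$, a family $(x_i)_{i\in A}$ with initial data in $\cS$ is admissible if $t=0$, or if $|\dot x_i|\leq R$, the defect is at most $\beta$, and for $i\in A$ and $0\leq s\leq t$,
\begin{equation}\label{approx}
\bigg|\dot x_i(s)-\dot x_i(0)-\int_0^s\Big(E(\cdot,x_i)+\frac1N\sum_{j\in A\setminus\{i\}}K(x_i-x_j)\Big)\bigg|\leq2\sigma.
\end{equation}
\end{definition}

The sets of a partition of $\{1,\dots,N\}$ are called \emph{clusters}, and $A(i)$ is the cluster of $i$. A pair is \emph{external} if its elements lie in different clusters.

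Fix $t\in[0,T]$ and marked trees on disjoint sets $A_1,\dots,A_n$, with $1\leq n\leq\ell^3$. Let $J$ be their union and let $\Psi x\in\R^{6|J|}$ collect their coordinates. If $t=0$ we set $\Omega:=\cS^N$. If $t>0$, we let $\Omega$ be the set of initial data $Z\in\cS^N$ for which the solution $x$ of \eqref{newton} exists on $[0,t]$ and the following holds. The given marked trees can be completed to a partition into clusters carrying marked trees, in such a way that $x$ is admissible on each cluster and
\begin{equation}\label{weak}
a_e\leq1\ \text{ for every external pair } e,\qquad \sum_{j\notin A(i)}a_{ij}\leq\ell^5\ \text{ for every } i.
\end{equation}
The main result of this section is the following.

\begin{theorem}\label{density}
For every Borel set $Q\subset\R^{6|J|}$,
\[
\PP(Z\in\Omega,\ \Psi x\in Q)\leq C^{|J|}\,|Q|.
\]
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item In Subsection \ref{ss1} we show that an admissible family is almost determined by its coordinates.
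\item In Subsection \ref{ss2} we solve the linearized equations of motion under a boundary condition which holds the close encounters in place.
\item In Subsection \ref{ss3} we integrate these solutions into a flow on initial data and bound its Jacobian.
\end{enumerate}

\subsection{Properties of marked trees}\label{ss1}

\begin{lemma}\label{dist}
If $r$ is a path with $|\dot r|\leq4R$, then for $s\in I_t$,
\begin{equation}\label{dist1}
|r(s)|_*\geq c\min\big(T,(Na[r])^{-1/2}\big).
\end{equation}
If $(x_i)_{i\in A}$ has speeds at most $2R$ and defect at most $8\beta$, then for $e\subset A$,
\begin{equation}\label{dist2}
|x_e(s)|\geq\frac1N,\qquad \tau_e(s)\leq C\sqrt{NT}\,|x_e(s)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $d:=|r(s)|_*$, with $r=x_e$ for the second statement. There is nothing to prove if $d>T$. Otherwise $I_t$ contains an interval of length $d$ containing $s$, and $|r|_*\leq Cd$ on it. Hence $a[r]\geq c/(Nd^2)$. The mean of $\tau_e$ on this interval is at least $\max(d/4,\tau_e(s)-d)$, so
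\[
8\beta\geq c\,\frac{d+\tau_e(s)}{Nd^2}.
\]
This gives $d\geq1/N$ and $\tau_e(s)\leq CNd^2$. We conclude with $\tau_e(s)\leq2T$.
\end{proof}

In particular, if $t>0$, all mutual distances are at least $1/N$ on $\Omega$. It follows that $\Omega$ is compact.

\begin{lemma}\label{tree}
Let $(\xi_i)_{i\in A}$ satisfy $\xi_o(0)=0$ and $\xi_\kappa(t_\kappa)=0$ for all edges. Assume that $\Psi\xi=0$, or that $\dot\xi_i(0)=0$ for all $i$. Then
\[
|\dot\xi_i|\leq5[\xi],\qquad |\xi_e(s)|\leq4\tau_e(s)[\xi],\qquad |\xi_i|\leq9T[\xi].
\]
\end{lemma}

\begin{proof}
For an edge $\kappa=\{i,j\}$, in both cases $\dot\xi_\kappa$ has mean zero on some interval. Thus $|\dot\xi_\kappa|\leq2([\xi_i]+[\xi_j])$ and $|\xi_\kappa(s)|\leq2|s-t_\kappa|([\xi_i]+[\xi_j])$. We sum over $\pi(e)$, where each vertex occurs at most twice, and use $|\dot\xi_o|\leq[\xi]$ and $|\xi_o|\leq T[\xi]$.
\end{proof}

From any family $\xi$ we can subtract the affine family with the same coordinates $(z,(y_\kappa,w_\kappa))$. This leaves $[\xi]$ unchanged, so
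\begin{equation}\label{affine}
\begin{gathered}
\bigg|\xi_e(s)-\sum_{\kappa\in\pi(e)}\pm\big(y_\kappa+(s-t_\kappa)w_\kappa\big)\bigg|\leq4\tau_e(s)[\xi],\\
|\xi_i|\leq9T[\xi]+C\Big(|z|+\sum_\kappa|y_\kappa|+T\sum_\kappa|w_\kappa|\Big),
\end{gathered}
\end{equation}
where the signs depend only on the orientation of the edges.

\begin{proposition}\label{stab}
Let $x,x'$ be admissible for the same marked tree, $\xi:=x-x'$ and $\Psi\xi=(z,(y_\kappa,w_\kappa))$. Then
\begin{equation}\label{stab1}
[\xi]\leq C\ell\sigma+C\beta\sum_\kappa|w_\kappa|+N^6\Big(|z|+\sum_\kappa|y_\kappa|\Big).
\end{equation}
If $\Psi x$ and $\Psi x'$ lie in a cube of side $N^{-10}$, then $[\xi]\leq C\ell\sigma$ and $|\xi_i|\leq C\ell T\sigma$.
\end{proposition}

\begin{proof}
If $t=0$ then $[\xi]=0$. Otherwise we subtract the two relations \eqref{approx} and use
\[
|K(y)-K(y')|\leq C|y-y'|\big(|y|^{-3}+|y'|^{-3}\big).
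\]
With $\dd a_e'$ the measure attached to $x'$, this yields
\[
[\xi]\leq8\ell\sigma+C\ell T\max_i\|\xi_i\|_\infty+C\sum_{e\subset A}\int|\xi_e|(\dd a_e+\dd a_e').
\]
Now insert \eqref{affine}. Both defects are at most $\beta$, we have $a_e,a_e'\leq N^5$, and $\ell T^2\leq\beta$. The terms containing $[\xi]$ are thus at most $C\beta[\xi]$ and can be absorbed, which gives \eqref{stab1}. The last assertion follows from \eqref{stab1} and \eqref{affine}.
\end{proof}

\subsection{Linearized equations}\label{ss2}

Let $t>0$ and let $x$ be a family of $N$ paths. We assume that there is a partition into clusters with marked trees, containing the given ones, such that
\begin{equation}\label{hyp}
\begin{gathered}
|\dot x_i|\leq2R,\qquad\text{every defect is at most }8\beta,\\
a_e\leq8\ \text{ for external pairs},\qquad \sum_{j\notin A(i)}a_{ij}\leq8\ell^5.
\end{gathered}
\end{equation}
Given $\mu_i\in[0,1]$, we consider the system
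\begin{equation}\label{lin}
\begin{gathered}
\dot\xi_i(s)=\dot\xi_i(0)+\int_0^s(H\xi)_i+g_i(s),\qquad 0\leq s\leq t,\\
(H\xi)_i:=\frac{\mu_i}N\sum_{j\neq i}\nabla K(x_i-x_j)(\xi_i-\xi_j),
\end{gathered}
\end{equation}
and we set $\|g\|:=\sum_i\|g_i\|_\infty$. In place of the initial data we prescribe the vector $\Theta\xi\in\R^{6N}$ defined by
\begin{equation}\label{theta}
\Theta\xi:=\bigg(\Psi\xi,\ \big(\dot\xi_i(0)\big)_{i\notin J},\ \Big(\xi_i(0)+\sum_{j\notin J,\,j\neq i}\int(\xi_i-\xi_j)\dd a_{ij}\Big)_{i\notin J}\bigg).
\end{equation}
The operator $\Theta$ depends on $x$. It does not depend on how the indices outside $J$ are partitioned, and this will be essential.

\begin{proposition}\label{linear}
Assume \eqref{hyp}. There are functions $\Gamma_e$ on $I_t$ with
\[
\int\Gamma_e\dd a_e\leq C\ell^5\min(1,a_e)
\]
and the following property. Let $\xi$ solve \eqref{lin} with $\Theta\xi=(0,0,p)$, and set
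\[
X:=\sum_i|p_i|+\beta\|g\|,\qquad \epsilon_e:=\sup_{I_t}\frac{|\xi_e|}{|x_e|}.
\]
Then:
\begin{enumerate}
\item $\beta[\xi]+\sum_i\|\xi_i\|_\infty\leq CX$ and $\sum_e\int|\xi_e|\dd a_e\leq C\ell^7X$.
\item $|\xi_e(s)|\leq X\,\Gamma_e(s)$ for all $e$ and $s$.
\item $\max_e\epsilon_e+\sum_e\epsilon_e\min(1,a_e)\leq C\ell^7\sqrt N\,X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X':=\sum_i|p_i|+\beta[\xi]$. In each cluster, choose constants $h_i\in\R^3$ such that $\zeta_i:=\xi_i-h_i$ satisfies $\zeta_o(0)=0$ and $\zeta_\kappa(t_\kappa)=0$. We have $h_i=0$ for $i\in J$, and Lemma \ref{tree} applies to $\zeta$ in every cluster. For $i\notin J$ the boundary condition reads
\begin{equation}\label{network}
h_i+\sum_{j\notin J}a_{ij}(h_i-h_j)=\tilde p_i:=p_i-\zeta_i(0)-\sum_{j\notin J}\int(\zeta_i-\zeta_j)\dd a_{ij}.
\end{equation}
By Lemma \ref{tree} and \eqref{hyp},
\[
\sum_i|\tilde p_i|\leq\sum_i|p_i|+C(\beta+\ell^6T)[\xi]\leq CX'.
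\]

We treat each Cartesian component of \eqref{network} separately. Multiplying by the sign of $h_i$ and summing gives $\sum_i|h_i|\leq CX'$. Next let $i,j$ belong to a cluster $A$ outside $J$, with $h_i>h_j$. Sum \eqref{network} over $S:=\{k\in A:h_k\geq h_i\}$. The pairs inside $S$ cancel, and the pairs joining $S$ to $A\setminus S$ give nonnegative terms, one of which is $a_{ij}(h_i-h_j)$. Therefore, for $e\subset A$,
\[
\max(1,a_e)|h_e|\leq Cm_A,\qquad m_A:=\sum_{k\in A}\Big(|\tilde p_k|+|h_k|+\sum_{l\notin A}a_{kl}|h_k-h_l|\Big).
\]
With $m_A:=0$ for $A\subset J$, we have $\sum_Am_A\leq C\ell^5X'$. Adding the bounds on $\zeta$, we obtain
\begin{equation}\label{point}
\sum_i\|\xi_i\|_\infty\leq CX',\qquad |\xi_e(s)|\leq4\tau_e(s)[\xi]_A+\frac{Cm_A}{\max(1,a_e)}\quad\text{for } e\subset A.
\end{equation}

A cluster contains at most $2\ell^2$ pairs, so \eqref{hyp} and \eqref{point} give $\sum_e\int|\xi_e|\dd a_e\leq C\ell^7X'$. Equation \eqref{lin} now shows that $[\xi]\leq C\ell^7X'+\|g\|$. Since $\ell^7\beta\to0$, we get $X'\leq2X$, which proves (1).

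For (2), take $\Gamma_e:=C(\tau_e/\beta+\ell^5/a_e)$ if $e$ is not external and $a_e\geq1$, and $\Gamma_e:=C$ in all other cases.

Finally $|x_e|^{-1}\leq C\sqrt{N\max(1,a_e)}$ by Lemma \ref{dist}. For an external pair $e=\{i,j\}$ this gives $\epsilon_e\leq C\sqrt N(\|\xi_i\|_\infty+\|\xi_j\|_\infty)$. For $e\subset A$, together with \eqref{dist2} and \eqref{point}, it gives
\[
\epsilon_e\leq C\sqrt N\big(\sqrt T\,[\xi]_A+m_A\big).
\]
Summing and using $\sqrt T\leq\beta$, we obtain (3).
\end{proof}

Taking $p=0$ and $g=0$, we see that $\Theta$ is injective on the solutions of the homogeneous system. These form a space of dimension $6N$, so $\Theta$ is bijective on it.

\subsection{Transport of the initial data}\label{ss3}

\begin{proof}[Proof of Theorem \ref{density}]
If $t=0$, then $\Psi x$ is a linear function of $(z_i(0))_{i\in J}$ with determinant $\pm1$, and the result is clear. Let $t>0$. We may assume that $Q$ is a cube of side at most $N^{-10}$ and that $\Omega_Q:=\Omega\cap\{\Psi x\in Q\}$ is not empty. Fix one point of $\Omega_Q$ and call $x^*$ its trajectory. For $\lambda\in[0,1]$, consider on $[0,t]$ the system
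\begin{equation}\label{homotopy}
\left\{
\begin{aligned}
&\ddot x_i=(1-\lambda)F_i(x)+\lambda\ddot x_i^*,&& i\in J,\\
&\ddot x_i=F_i(x),&& i\notin J.
\end{aligned}\right.
\end{equation}
Let $x(\lambda,Z)$ be its solution with initial data $Z$. Put $P:=D_Zx$ and $B:=\Theta P$, where $\Theta$ is computed at $x(\lambda,Z)$. Consider the open set of those $(\lambda,Z)$ for which the solution exists, all distances exceed $N^{-2}$ on $I_t$, and the matrix $B$ is invertible. On it we define the smooth vector field
\[
U:=-B^{-1}\Theta\,\partial_\lambda x.
\]
Along an integral curve $\dd Z/\dd\lambda=U$, the derivative of the trajectory is $\xi:=PU+\partial_\lambda x$. It satisfies $\Theta\xi=0$, so $\Psi x$ is constant along the curve. It solves \eqref{lin} with $\mu_i=1$, $g_i=0$ for $i\notin J$, and
\[
\mu_i=1-\lambda,\qquad g_i(s)=\int_0^s\big(\ddot x_i^*-F_i(x)\big)\qquad\text{for } i\in J.
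\]

\begin{claim}\label{flow}
An integral curve starting in $\Omega_Q$ exists up to $\lambda=1$. Along it \eqref{hyp} holds and $X=\beta\|g\|\leq C\ell^{-13}N^{-1/2}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{flow}]
We keep the partition and the marked trees of the starting point. At $\lambda=0$ we have $\|g\|=[x-x^*]_J\leq C_0\ell^4\sigma$ by Proposition \ref{stab}. Consider the three conditions
\[
|x_e(s)|\geq\tfrac12|x_e(s)|_{\lambda=0}\ \text{ for all } e,s,\qquad |\dot x_i|\leq2R,\qquad \|g\|\leq2C_0\ell^4\sigma.
\]
They imply \eqref{hyp} and the stated bound on $X$. As long as they hold, Proposition \ref{linear} and Lemma \ref{tree} give
\begin{gather*}
\Big|\frac{\dd}{\dd\lambda}\ln|x_e|\Big|\leq\epsilon_e\leq C\ell^{-6},\qquad \Big|\frac{\dd\dot x_i}{\dd\lambda}\Big|\leq5[\xi]\leq C\ell^4\sigma,\\
\Big\|\frac{\dd g}{\dd\lambda}\Big\|\leq C\sum_e\int|\xi_e|\dd a_e\leq C\ell^{-6}N^{-1/2}.
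\end{gather*}
So none of the conditions becomes an equality. The curve is bounded, and $B$ is invertible wherever the conditions hold. Hence it stays in a compact subset of the domain of $U$.
\end{proof}

\begin{claim}\label{jac}
Along these curves $|\div U|\leq C/\ell$.
\end{claim}

\begin{proof}[Proof of Claim \ref{jac}]
Let $\Theta'[\eta]$ be the derivative of $\Theta$ when $x$ varies in the direction $\eta$. Let $P'$ and $H'$ be the derivatives of $P$ and $H$ along the curve. Differentiating $\Theta(PU+\partial_\lambda x)=0$ with respect to $Z$ gives
\[
\div U=-\tr\big(B^{-1}\Theta'[P\,\cdot\,]\xi\big)-\tr\big(B^{-1}\Theta P'\big)=:-T_1-T_2.
\]
By Claim \ref{flow} and Proposition \ref{linear} (3),
\[
\sum_e\epsilon_e\min(1,a_e)\leq C\ell^{-6}.
\]

For a pair $e=\{i,j\}$ outside $J$, with $i<j$, let $p^{e,s}$ be the vector $(0,0,p)$ whose only nonzero entries are $p_i=-p_j=\xi_e(s)$. From \eqref{theta},
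\[
\Theta'[\eta]\xi=-3\sum_{e\cap J=\emptyset}\int p^{e,s}\,\frac{x_e(s)\cdot\eta_e(s)}{|x_e(s)|^2}\dd a_e(s).
\]
This is a superposition of maps of rank one, so
\[
T_1=-3\sum_{e\cap J=\emptyset}\int\frac{x_e(s)\cdot(PB^{-1}p^{e,s})_e(s)}{|x_e(s)|^2}\dd a_e(s).
\]
The family $PB^{-1}p^{e,s}$ solves \eqref{lin} with $g=0$ and boundary value $p^{e,s}$. By Proposition \ref{linear} (2),
\[
|T_1|\leq C\sum_e\epsilon_e\int\Gamma_e\dd a_e\leq C\ell^{-1}.
\]

For $0<s<t$ and $u\in\R^{3N}$, let $L_su$ be the solution of \eqref{lin} with $g=u\mathbf 1_{[s,t]}$ which vanishes before time $s$. Then $G_su:=L_su-PB^{-1}\Theta L_su$ solves the same equation, and $\Theta G_su=0$. By Proposition \ref{linear} (2),
\[
|(G_su)_e(s)|\leq\beta\,\Gamma_e(s)\sum_i|u_i|.
\]
Duhamel's formula reads $P'=\int_0^tL_sH'(s)P(s)\dd s$. Since $(L_su)(s)=0$, cyclicity of the trace gives
\[
T_2=-\int_0^t\tr\big(H'(s)G_s(s)\big)\dd s.
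\]
The matrix $H'(s)$ is a sum over pairs. The term of $e$ acts on a family $\eta$ only through $\eta_e$, and takes its values on the two indices of $e$. Its norm is at most $C(\epsilon_e+\mathbf 1_{e\cap J\neq\emptyset})N^{-1}|x_e|^{-3}$, where the indicator comes from the derivative of $\mu_i$. As $|J|\leq2\ell^4$, we conclude that
\[
|T_2|\leq C\ell^5\beta\sum_e\big(\epsilon_e+\mathbf 1_{e\cap J\neq\emptyset}\big)\min(1,a_e)\leq C\ell^{14}\beta.\qedhere
\]
\end{proof}

Let $Z\mapsto Z'=(z_i')$ be the time-one map of the flow. It is injective, and by Claim \ref{jac} its Jacobian is at least $1/2$ on $\Omega_Q$. At $\lambda=1$ the family $(x_i-x_i^*)_{i\in J}$ is affine, with coordinates in $Q-\Psi x^*$. Hence $(z'_i)_{i\in J}$ belongs to a fixed set of volume $|Q|$. The other initial velocities do not move, so Proposition \ref{linear} (1) gives
\[
\sum_{i\notin J}|z_i'-z_i|\leq N^{-1/2}.
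\]

It remains to compare the densities. Since $|\nabla f_0|^2\leq2\|\nabla^2f_0\|_\infty f_0$, the function $\sqrt{f_0}$ is Lipschitz, with constant $L$ say. Let $\tilde f:=\max(f_0,4L^2/N)$ on the unit neighbourhood of $\cS$, and $\tilde f:=0$ elsewhere. Then $\int\tilde f\leq1+C/N$. For $z\in\cS$ and $|z-z'|\leq1$,
\[
f_0(z)\leq\tilde f(z')\big(1+\tfrac12\sqrt N|z-z'|\big)^2\leq\tilde f(z')\exp\big(\sqrt N|z-z'|\big).
\]
Thus $\prod_if_0(z_i)\leq3\|f_0\|_\infty^{|J|}\prod_{i\notin J}\tilde f(z_i')$ on $\Omega_Q$. Changing variables, we get
\[
\PP(\Omega_Q)\leq6\,\|f_0\|_\infty^{|J|}\,(1+C/N)^N|Q|.\qedhere
\]
\end{proof}

\section{Mean-field limit}\label{sec3}

We now let the time $t$ increase and build the clusters along the solution of \eqref{newton}. A pair is a \emph{bond} if $W_e\geq1$; note that $W_e$ increases with $t$. For a cluster $A$, let $D(A)$ be the least defect among all marked trees on $A$. Set $\alpha:=\ell^{-26}$ and
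\[
\mathcal E_i:=\sup_{0\leq s\leq t}\bigg|\int_0^s\Big(\frac1N\sum_{j\notin A(i)}K(x_i-x_j)-E(\cdot,x_i)\Big)\bigg|.
\]

We start at $t=0$ from singletons, and we merge two clusters whenever a bond joins them. Simultaneous mergers are made one at a time. Here and below, choices are made by ordering the particles according to their initial positions, so that the construction is exchangeable. We stop as soon as a cluster has more than $\ell$ elements. Once the mergers of time $0$ are completed, we also stop as soon as $t=T$ or one of the following inequalities fails:
\begin{equation}\label{stop}
|v_i|<R,\qquad D(A)<\alpha,\qquad \sum_{j\notin A(i)}a_{ij}<\ell^5,\qquad \mathcal E_i<\sigma.
\end{equation}
Let $t_*$ be the final time. Lemma \ref{dist} keeps the particles apart until then, so the solution exists on $[0,t_*]$. Unless we say otherwise, all quantities refer from now on to $I_{t_*}$ and to the final partition.

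Every cluster is connected by bonds and has at most $2\ell$ elements. If $t_*>0$, then
\begin{equation}\label{final}
\begin{gathered}
W_e\leq1\ \text{ for external pairs},\qquad |v_i|\leq R,\\
D(A)\leq3\alpha,\qquad \sum_{j\notin A(i)}a_{ij}\leq\ell^5,\qquad \mathcal E_i\leq2\sigma.
\end{gathered}
\end{equation}
Indeed these quantities are continuous between mergers. At a merger at positive time, the pairs joining the two clusters $A,A'$ have $W_e\leq1$. So $\mathcal E_i$ changes by at most $\ell N^{-1/2}$, by \eqref{kick}, and joining two optimal trees by one edge gives $D(A\cup A')\leq D(A)+D(A')+2T\ell^2$. The first bound in \eqref{final} also holds if $t_*=0$ and no cluster has more than $\ell$ elements.

The bounds \eqref{final} remain true on $I_t$ for $t\leq t_*$. For the defect, it suffices to replace each $t_\kappa$ by $\min(t_\kappa,t)$.

In each cluster we choose a spanning tree of bonds which maximizes $\sum_\kappa a_\kappa$, and we call it the \emph{maximal tree}. By an exchange of edges,
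\begin{equation}\label{maxtree}
a_\kappa\geq a_e\qquad\text{for every bond } e\subset A\text{ and every }\kappa\in\pi(e).
\end{equation}
Let $M_e$ be the interval between the first and third quartiles of the measure $\dd a_e$. For the maximal tree we define
\[
Y(A):=\min_{t_\kappa\in M_\kappa}\ \sum_{\text{bonds } e\subset A}a_e\int_{I_{t_*}}\chi\big(\tau_e(s),|x_e(s)|_*\big)\dd s,\qquad
\chi(\tau,d):=\frac1T+\frac1d+\frac{\tau^2}{d^3}.
\]
We write $Y_i:=Y(A(i))$. Then $Y(A)=0$ for a singleton and $Y(A)\geq1$ otherwise. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Ycontrols}
\sum_{\text{bonds } e\subset A}W_e\leq Y(A),\qquad D(A)\leq4\ell^2T+C\ell\sqrt{Y(A)/N}.
\end{equation}
By \eqref{kick}, the impulse that particle $i$ receives from its own cluster is at most $2\ell\sqrt{(1+Y_i)/N}$. With $\mathcal E_i\leq2\sigma$ and Gr\"onwall's lemma we obtain
\begin{equation}\label{dev}
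|v_i-\bar v_i|+T^{-1}|x_i-\bar x_i|\leq C\sigma\sqrt{1+Y_i}\qquad\text{on } I_{t_*}.
\end{equation}

Theorem \ref{main} will follow from the next two propositions.

\begin{proposition}\label{count}
Let $1\leq n\leq\ell^3$, let $2\leq p_1,\dots,p_n\leq2\ell$, and let $\phi\geq0$ be integrable on $\cS$. Then
\[
\EE\sum_{A_1,\dots,A_n}\prod_{\nu=1}^n\Big(Y(A_\nu)\sum_{o\in A_\nu}\phi(z_o(0))\Big)\leq\prod_{\nu=1}^n\Big(N\|\phi\|_{L^1}(C\ell^3T)^{p_\nu-1}\Big),
\]
where the sum runs over distinct clusters with $|A_\nu|=p_\nu$.
\end{proposition}

\begin{proposition}\label{field}
Outside an event of probability at most $1/N$, the conditions
\begin{equation}\label{good}
\max_A|A|\leq\ell,\qquad \sum_iY_i\leq N\ell^{-60}
\end{equation}
imply that $\sum_{j\notin A(i)}a_{ij}\leq C\ell^4$ and $\mathcal E_i\leq C\ell^4N^{-1/2}$ for all $i$.
\end{proposition}

\subsection{Proof of Proposition \ref{count}}

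We first check that the maximal tree can be used in Theorem \ref{density}.

\begin{claim}\label{kruskal}
If $t_*>0$ and $t_\kappa\in M_\kappa$ for all edges, the defect of the maximal tree is at most $\beta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{kruskal}]
Take a marked tree with defect $D:=D(A)$, and denote its objects by $\pi^0$ and $t^0$. Let $e\subset A$ be any pair, $\kappa\in\pi^0(e)$ and $u\in M_e$. At least a quarter of the mass of $\dd a_e$ lies on the side of $u$ away from $t^0_\kappa$. Therefore
\begin{equation}\label{quartile}
|u-t^0_\kappa|\leq4D/a_e,\qquad \int|s-u|\dd a_e(s)\leq5D.
\end{equation}
So an edge of the maximal tree contributes at most $5D$ to the defect. A pair which is not a bond contributes at most $2T$.

Let $e$ be a bond which is not an edge, choose $t_e\in M_e$, and consider the cycle $\mathfrak c:=\pi(e)\cup\{e\}$. Say that $e',e''\in\mathfrak c$ are neighbours if $\pi^0(e')\cap\pi^0(e'')\neq\emptyset$. By \eqref{maxtree} and \eqref{quartile}, neighbours satisfy $|t_{e'}-t_{e''}|\leq8D/a_e$.

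This relation connects $\mathfrak c$. Indeed the sum modulo $2$ of the sets $\pi^0(e')$, $e'\in\mathfrak c$, has no boundary and lies in a tree, so it is empty. Different classes use disjoint edges, so the sum over each class is empty too. Every vertex then has even degree in that class, which is impossible for a nonempty proper subset of a cycle.

Hence $|t_\kappa-t_e|\leq16\ell D/a_e$ for $\kappa\in\pi(e)$, and $\int\tau_e\dd a_e\leq C\ell D$. The total defect is at most $C\ell^3(\alpha+T)\leq\beta$.
\end{proof}

The relative position of a pair which is not an edge is not a coordinate. The next claim deals with this. Fix $t$, a marked tree, a pair $e$ and $s\in I_t$. Let $\kappa_*\in\pi(e)$ be an edge with $|s-t_{\kappa_*}|=\tau_e(s)=:\tau>0$. Let $d$ be the lower semicontinuous envelope of the function
\[
\psi\longmapsto\inf\{|x_e(s)|_*:\ x\text{ admissible},\ \Psi x=\psi\}\in[N^{-2},+\infty].
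\]

\begin{claim}\label{closing}
For fixed values of all coordinates other than $w_{\kappa_*}$,
\[
\int_{|w_{\kappa_*}|\leq2R}\chi(\tau,d)\dd w_{\kappa_*}\leq\frac CT+C\min\Big(\frac\ell\tau,N^6\Big).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{closing}]
Suppose that $d<b$ at two values of $w_{\kappa_*}$ which differ by $w$. There are admissible families with $|x_e(s)|<b$ and with coordinates arbitrarily close to these two points. Apply \eqref{affine} to their difference and pass to the limit. If $t=0$ we get $\tau|w|\leq2b$. If $t>0$, we use \eqref{stab1} and get
\[
\tau|w|\leq2b+C\tau(\ell\sigma+\beta|w|),
\]
where $\tau\ell\sigma\leq C\ell^6\sqrt T\,b\leq b$ by \eqref{dist2}. In both cases $|w|\leq Cb/\tau$, so the set $\{d<b\}$ has measure at most $C(b/\tau)^3$. Summing over dyadic values of $b$ between $N^{-2}$ and $\tau$, we bound the integral by $C/T+C\ell/\tau$. The other bound follows from $d\geq N^{-2}$.
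\end{proof}

Consider one cluster $A$ with $p\geq2$ elements. We bound the minimum defining $Y(A)$ by the average for the probability measure
\[
\prod_\kappa2\,\mathbf 1_{M_\kappa}(t_\kappa)\frac{\dd a_\kappa(t_\kappa)}{a_\kappa}.
\]
For each bond $e$ and time $s$, select an edge $\kappa_*$ as above. By \eqref{maxtree}, $a_e/a_{\kappa_*}\leq1=T^{-1}\int_{-T}^0\dd t'_{\kappa_*}$. The other edges are bonds, so $1/a_\kappa\leq q_\kappa$, and we write $q_\kappa$ as an integral in $t'_\kappa$. This gives
\begin{equation}\label{expand}
\begin{aligned}
Y(A)\leq\sum_{e,\kappa_*}\int\,&\frac{2\chi\big(|s-t_{\kappa_*}|,|x_e(s)|_*\big)}{NT|y_{\kappa_*}|_*^3}\\
&\times\prod_{\kappa\neq\kappa_*}2\,\omega(t'_\kappa-t_\kappa,y_\kappa,w_\kappa)\ \dd s\prod_\kappa\dd t_\kappa\dd t'_\kappa,
\end{aligned}
\end{equation}
where
\[
\omega(\tau,y,w):=\frac1{N|y|_*^3}\Big(\frac1T+\frac1{|y+\tau w|_*}\Big).
\]
The integral is over times in $I_{t_*}$ such that $t_\kappa\in M_\kappa$ and $|s-t_{\kappa_*}|=\tau_e(s)$.

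Now take the product of \eqref{expand} over the $n$ clusters. We sum over all possible rooted trees and extend the time integrals to $[-T,T]$, putting the random constraints in an indicator. Fix the trees and the times, and let $t$ be the largest of $0$ and of these times. When the indicator is nonzero we have $t\leq t_*$. By \eqref{final} and Claim \ref{kruskal}, the initial data then belong to the set $\Omega$ attached to $t$ and to these marked trees. Moreover $|y_\kappa|\leq C$, $|w_\kappa|\leq2R$, and we can replace $|x_e(s)|_*$ by its lower bound $d$, which is a function of the coordinates.

Theorem \ref{density} thus bounds the expectation by $C^{p_1+\dots+p_n}$ times an integral over the coordinates, which factorizes over the clusters. In each cluster we integrate first in $w_{\kappa_*}$ with Claim \ref{closing}. The resulting bound has integral at most $C\ell^2$ in $s$. Since $\int_{|y|\leq C}|y|_*^{-3}\dd y\leq C\ell$, the edge $\kappa_*$ contributes $C\ell^3T/N$. For the other edges, $\int_{|w|\leq C}|y+\tau w|_*^{-1}\dd w\leq C\min(|\tau|^{-1},N^2)$, whence
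\begin{equation}\label{edge}
\iint_{[-T,T]^2}\iint_{|y|,|w|\leq C}\omega(s'-s,y,w)\dd y\dd w\dd s\dd s'\leq\frac{C\ell^2T}N.
\end{equation}
The root contributes $\|\phi\|_{L^1}$. There are $\binom Npp^{p-1}\leq(3N)^p$ rooted trees with $p$ vertices and at most $p^3$ choices of $(e,\kappa_*)$. The product of these bounds is the one announced. \qed

\subsection{Proof of Proposition \ref{field}}

A particle which has been strongly deflected is far from its characteristic. We therefore compare it with a path taken from a deterministic list.

\begin{claim}\label{net}
There is a deterministic set $\mathcal G$ of at most $\exp(C\ell^2)$ paths, with speed at most $R$ and initial data in $\cS$, with the following property. For every $i$ and every $t\in N^{-10}\mathbb Z\cap[0,t_*]$, some $\gamma\in\mathcal G$ is defined on $I_t$ and satisfies
\begin{equation}\label{close}
|x_i-\gamma|\leq C\ell T\sigma\qquad\text{on } I_t.
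\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{net}]
Consider all times $t$ in the grid $N^{-10}\mathbb Z$ and all marked trees on $\{1,\dots,p\}$, $p\leq2\ell$, whose times lie in this grid. Divide the bounded range of the coordinates into cubes of side $N^{-10}$. This makes at most $N^{C\ell}$ choices. For each of them select one admissible family with coordinates in the cube, if there is one, and put its paths in $\mathcal G$.

Rounding the times of a marked tree changes the defect by at most $C\ell^2N^{-5}$. By \eqref{final}, the motion of $A(i)$ on $I_t$ is therefore admissible for one of these trees, after relabelling. Proposition \ref{stab} gives \eqref{close}.
\end{proof}

For a path $\gamma$ on $I_t$ with speed at most $R$ and initial data in $\cS$, we set
\[
\phi_j:=W[\gamma-\bar x_j],\qquad \eta_j:=\min\big(1,(1+Y_j)\phi_j\big).
\]

\begin{claim}\label{compare}
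Assume \eqref{good}, $t\leq t_*$ and \eqref{close}. If $j\neq i$ and $\eta_j<1$, then on $I_t$,
\[
a_{ij}\leq8\eta_j,\qquad \frac1N\int_0^t|K(x_i-x_j)-K(\gamma-\bar x_j)|\leq\frac{\eta_j}{\sqrt N}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{compare}]
Put $b:=\sqrt{(1+Y_j)/N}\leq2\ell^{-30}$. By \eqref{dev} and \eqref{close}, the paths $x_i-x_j$ and $\gamma-\bar x_j$ differ by at most $C\ell^6Tb$. Since $\phi_j<1/(1+Y_j)$, Inequality \eqref{dist1} gives $|\gamma-\bar x_j|\geq c\min(T,b)$, which is more than twice as large. Hence $a_{ij}\leq8\phi_j$, and the integral is at most $C\ell^6Tb\,\phi_j$.
\end{proof}

Fix $\gamma\in\mathcal G$, defined on $I_t$. We have $\phi_j=\phi(z_j(0))$ for a deterministic function $\phi$ on $\cS$. For $s\neq s'$, the map
\begin{equation}\label{twotimes}
z_j(0)\longmapsto\Big(\bar x_j(s),\frac{\bar x_j(s')-\bar x_j(s)}{s'-s}\Big)
\end{equation}
differs from the identity by a map with Lipschitz constant at most $CT$. Changing variables and using \eqref{edge}, we find
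\begin{equation}\label{phiL1}
\|\phi\|_{L^1}+\EE\phi_j\leq C\ell^2T/N.
\end{equation}

Consider the independent random vectors
\[
V_j:=\mathbf 1_{\phi_j\leq1}\,\frac1N\int_0^tK(\gamma-\bar x_j).
\]
By \eqref{kick} and \eqref{dist1}, $N|V_j|^2\leq\min(1,\phi_j)$. Recall that $\EE K(\gamma(s)-\bar x_j(s))=E(s,\gamma(s))$. The distances below $N^{-2}$ contribute at most $CN^{-2}$ to this expectation, because $\rho$ is bounded. Using \eqref{kick} for the other distances, we get
\[
\bigg|N\,\EE V_j-\int_0^tE(\cdot,\gamma)\bigg|\leq CN^{-2}+\sqrt N\,\EE\big[\sqrt{\phi_j}\,\mathbf 1_{\phi_j>1}\big]\leq N^{-1/2}.
\]
By \eqref{phiL1} and Bernstein's inequality, outside an event of probability $C\exp(-c\ell^3)$,
\begin{equation}\label{lln}
\bigg|\sum_jV_j-\int_0^tE(\cdot,\gamma)\bigg|\leq\frac{\ell^3}{\sqrt N},\qquad \sum_j\min(1,\phi_j)\leq\ell^3.
\end{equation}

Next let
\[
S:=\sum_{|A|\geq2}\min\Big(1,Y(A)\sum_{o\in A}\phi_o\Big),\qquad n:=\ell^3.
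\]
The terms of $S$ lie in $[0,1]$. If $S\geq2n$, the sum of their products over ordered $n$-tuples of distinct clusters is thus at least $n^n$. By Proposition \ref{count} and \eqref{phiL1}, the expectation of that sum is at most $1$. So $\PP(S\geq2n)\leq n^{-n}$.

A union bound shows that, outside an event of probability $1/N$, all $\gamma\in\mathcal G$ satisfy \eqref{lln} and
\[
\sum_j\eta_j\leq\ell^3+2\ell S\leq5\ell^4.
\]
Assume this and \eqref{good}, and take $i,t,\gamma$ as in Claim \ref{net}. For $j\notin A(i)$ we have, on $I_t$,
\[
a_{ij}\leq8\eta_j,\qquad \bigg|\frac1N\int_0^tK(x_i-x_j)-V_j\bigg|\leq\frac{2\eta_j}{\sqrt N}.
\]
This is Claim \ref{compare} if $\eta_j<1$, and it follows from $W_{ij}\leq1$ and \eqref{kick} if $\eta_j=1$. Also $\sum_{j\in A(i)}|V_j|\leq\ell N^{-1/2}$. Summing over $j$ and using \eqref{lln}, we obtain both estimates at the grid times. Over a time $N^{-10}$ the quantities involved change by at most $CN^{-4}$, which ends the proof. \qed

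\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Proposition \ref{count} with $n=1$ and $\phi=1$ gives
\begin{equation}\label{meanY}
\EE\sum_iY_i\leq CN\ell^3T,\qquad \PP\big(\max_A|A|>\ell\big)\leq CN(C\ell^3T)^\ell\leq\frac1N.
\end{equation}
By Markov's inequality, \eqref{good} and the conclusion of Proposition \ref{field} hold with probability at least $1-C\ell^{-7}$. On this event, \eqref{dev} and \eqref{Ycontrols} give
\[
|v_i-\bar v_i|\leq C\ell^{-25},\qquad D(A)\leq C\ell^{-29}.
\]
So all the inequalities \eqref{stop} hold in the final state, and no cluster has more than $\ell$ elements. The construction can only have stopped because $t_*=T$. The lower bound on the distances follows from Lemma \ref{dist}. Estimate \eqref{rate} follows from \eqref{dev} and $\sum_iY_i\leq N$.

For the corollary, \eqref{rate} allows us to replace $z_i$ by $\bar z_i$. The variables $\phi(\bar z_i(t))-\phi(0)$ are independent, bounded and Lipschitz in $t$. We conclude by Hoeffding's inequality on a time grid of mesh $1/N$. \qed

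\subsection{Proof of Theorem \ref{clt}}

We first reduce the problem to a sum of independent terms.

\begin{claim}\label{reduce}
In probability,
\[
\sqrt{\frac NT}\ \sup_{0\leq s\leq T}\bigg|v_1(s)-\bar v_1(s)-\int_0^s\Big(\frac1N\sum_{j\geq2}K(\bar x_1-\bar x_j)-E(\cdot,\bar x_1)\Big)\bigg|\longrightarrow0.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{reduce}]
Let $m_{ij}:=\min(1,W[\bar x_i-\bar x_j])$, computed on $I_T$, and $S_i:=\sum_{j\neq i}(1+Y_j)m_{ij}$. Conditionally on $z_j(0)$, the bounds \eqref{phiL1} and \eqref{lln} apply to $\gamma=\bar x_j$ and the other particles. Thus $\EE\sum_{i\neq j}m_{ij}\leq C\ell^2T$ for each $j$, and the event $\mathcal M:=\{\max_j\sum_{i\neq j}m_{ij}\leq\ell^3\}$ has probability tending to $1$. By exchangeability and \eqref{meanY},
\[
\EE[S_1\mathbf 1_{\mathcal M}]\leq C\ell^6T,\qquad \PP(A(1)\neq\{1\})\leq\EE Y_1\leq C\ell^3T.
\]
With probability tending to $1$ we therefore have \eqref{good}, $t_*=T$, $A(1)=\{1\}$ and $S_1\leq\ell^7T$. By \eqref{dev}, Claim \ref{compare} then applies to $i=1$, $\gamma=\bar x_1$ and every $j\geq2$. It bounds the supremum by $\ell^7TN^{-1/2}$, and $\ell^7\sqrt T\to0$.
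\end{proof}

We now condition on $z_1(0)=(x,v)\in\cS$, so that the paths $r_j:=\bar x_1-\bar x_j$ are independent. Let
\[
\delta:=(NT)^{-1/2}\ell^{-1/4},\qquad K_\delta(y):=K(y)\mathbf 1_{|y|\geq\delta}.
\]
Using a time grid of mesh $\delta$, the probability that some $r_j$ enters the ball of radius $\delta$ is at most $CNT\delta^2\to0$. So we can replace $K$ by $K_\delta$. The expectation of the integral in Claim \ref{reduce} is then $O(T\delta)=o(\sqrt{T/N})$. It remains to apply Lindeberg's theorem to the sum of the variables
\[
\Lambda_j(t):=\frac1{\sqrt{NT\ln N}}\int_0^{Tt}K_\delta(r_j(s))\dd s,\qquad j\geq2,
\]
after centering. The centering does not affect the limiting covariance, since $N|\EE\Lambda_j|^2\leq CT/\ell$.

Let $\tau:=s'-s$. By \eqref{twotimes}, the density of $(r_j(s),(r_j(s')-r_j(s))/\tau)$ has bounded support and converges uniformly to $f_0(x-y,v-w)$. We also have
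\begin{align*}
\int|K_\delta(y)||K_\delta(y+w)|\dd y&\leq C\min\big(|w|^{-1},\delta^{-1}\big),\\
\int K(y)\otimes K(y+w)\dd y&=2\pi\nabla^2|w|=\frac{2\pi}{|w|}\Big(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\Big),
\end{align*}
the identity being obtained by Fourier transform. Rescaling $y$ by $|\tau|$ and using dominated convergence, we get
\[
|\tau|\ \EE\big[K_\delta(r_j(s))\otimes K_\delta(r_j(s'))\big]\longrightarrow\mathbb D(x,v)
\]
uniformly for $\ell\delta\leq|\tau|\leq T$. The range $|\tau|\leq\ell\delta$ contributes $O(T\ln\ell)$ to the double time integral. Since $2\ln(T/(\ell\delta))\sim\ln N$, we obtain
\[
N\,\EE\big[\Lambda_j(t)\otimes\Lambda_j(t')\big]\longrightarrow\min(t,t')\,\mathbb D(x,v).
\]

Finally fix $0<u<1$. If $|\dot r_j(0)|\geq u$, then for large $N$ the component of $\dot r_j$ along $\dot r_j(0)$ stays above $u/2$. Hence $\int_0^T|K_\delta(r_j)|\leq C/(u\delta)$, and $|\Lambda_j|\leq Cu^{-1}\ell^{-1/4}\to0$. For the slow pairs, the first integral bound above gives
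\[
N\,\EE\big[|\Lambda_j(t)|^2\,\mathbf 1_{|\dot r_j(0)|<u}\big]\leq Cu^2.
\]
As $u$ is arbitrary, Lindeberg's condition holds. This proves the convergence for each value of $z_1(0)$, and we conclude by integrating against $f_0$. \qed

\end{document}
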